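\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bF}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\bn}{\mathbf{n}}\newcommand{\bv}{\mathbf{v}}
\newcommand{\ord}{\operatorname{ord}}

\title[Primitive solutions of cubic Thue equations]
{On primitive solutions of cubic Thue equations and a conjecture of
Erd\H{o}s, Stewart and Tijdeman}
\author{Claude}
\date{Autonomous unpublished manuscript}

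\begin{document}

\begin{abstract}
Erd\H{o}s, Stewart and Tijdeman suggested that the number of coprime integer solutions of a
Thue equation $F(x,y)=\lambda$ is bounded in terms of the degree of $F$ alone.
We show that this is false in degree three, and that every cubic field gives counterexamples.
Any cubic Thue equation with infinitely many rational solutions is equivalent over $\bQ$ to
equations with $\gg(\log|\lambda|)^{1/3}$ coprime solutions, and this order is best possible
when the associated Mordell--Weil group is infinite cyclic. By varying the curve, we obtain
irreducible cubic Thue equations with more than $(\log\lambda)^{5/7-\varepsilon}$ coprime
solutions.
\end{abstract}

\maketitle

\section{Introduction}\label{seIntro}

Let $F\in\bZ[X,Y]$ be a form of degree $d\geq3$ with discriminant $D(F)\neq0$, and let
$\lambda$ be a non-zero integer. A solution $(x,y)\in\bZ^2$ of the Thue equation
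\begin{align}
F(X,Y)=\lambda\label{eqThue}
\end{align}
is \textit{primitive} if $\gcd(x,y)=1$. We write $\cN(F,\lambda)$ for the number of primitive
solutions.

For irreducible $F$, Bombieri--Schmidt \cite{BS87} proved that
\begin{align}
\cN(F,\lambda)\ll d^{\,1+\omega(\lambda)},\label{eqBS}
\end{align}
where $\omega(\lambda)$ is the number of prime divisors of $\lambda$. This was refined by
Stewart \cite{Ste91}. For $d=3$ and $\lambda=1$, Bennett \cite{Ben01} obtained the bound $10$
and Okazaki \cite{Oka02} the bound $7$ for large discriminant. A recent preprint of
Chudnovsky \cite{Chu26} gives the bound $6$ with one exception. For the simplest cubic forms
\[
F_m(X,Y)=X^3-mX^2Y-(m+3)XY^2-Y^3
\]
and the divisors $\lambda$ of $m^2+3m+9$, Hoshi \cite{Hos11} found all solutions by relating
them to isomorphisms between the simplest cubic fields. In that family $\omega(\lambda)$ is
unbounded, yet $\cN(F_m,\lambda)$ never exceeds $9$.

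If imprimitive solutions are counted as well, there is no absolute bound for $d=3$.
Mahler \cite{Mah35} showed that for each cubic form there are infinitely many $\lambda$ for
which (\ref{eqThue}) has $\gg(\log|\lambda|)^{1/4}$ solutions. The exponent was raised to $1/3$
by Silverman \cite{Sil83} and to $1/2$ by Stewart \cite{Ste08}. Silverman also obtained
$r/(r+2)$ for any form having a twist of rank $r$. These constructions multiply many rational
points by a common denominator, so the resulting solutions have large common factors.
Erd\H{o}s--Stewart--Tijdeman \cite{EST88} suggested that primitive solutions behave differently
(see \cite[Section 6]{Ste91}, cf.\ also \cite{LT02}).

\begin{conjecture}[Erd\H{o}s--Stewart--Tijdeman]
For each $d\geq 3$ there is a number $c(d)$ such that $\cN(F,\lambda)\leq c(d)$ for all $F$ of
degree $d$ with $D(F)\ne0$ and all $\lambda\ne0$.
\end{conjecture}

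For $d\geq4$ the curve $F(X,Y)=\lambda Z^d$ has genus at least $3$, and the statement follows
from the Bombieri--Lang conjecture by Caporaso--Harris--Mazur \cite{CHM97}.
Lorenzini--Tucker \cite{LT02} proved a bound depending only on $d$ when the Mordell--Weil rank
of the Jacobian is smaller than the genus.

We show that the conjecture is false for $d=3$. Two Thue equations $F=\lambda$ and
$F'=\lambda'$, both with integer coefficients, will be called \textit{$\bQ$-equivalent} if
$F'/\lambda'=(F/\lambda)\circ A$ for some $A\in\mathrm{GL}_2(\bQ)$. Their rational solutions are
then in bijection.

\begin{theorem}\label{thmain}
Let $F=\lambda$ be a cubic Thue equation. The numbers $\cN(F',\lambda')$, where $F'=\lambda'$
runs over the $\bQ$-equivalent equations, are unbounded if and only if $F=\lambda$ has
infinitely many rational solutions. In that case there is $c>0$ such that, for every
$N\geq1$, some $\bQ$-equivalent equation satisfies
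\[
\cN(F',\lambda')\geq N\qquad\text{and}\qquad\log|\lambda'|\leq cN^3.
\]
\end{theorem}

Thus for $d=3$ boundedness fails as soon as the rank condition of \cite{LT02} fails. The
theorem applies, for instance, to $F_m=1$ for every $m\geq-1$ with $m\neq3$.

\begin{corollary}\label{corfield}
Let $K$ be a cubic field and $N\geq1$. There are an algebraic integer $\theta$ with
$K=\bQ(\theta)$ and an integer $\lambda\neq0$ such that
$\mathrm{N}_{K/\bQ}(x-\theta y)=\lambda$ has at least $N$ solutions in coprime integers $x,y$.
\end{corollary}

The exponent $3$ in Theorem \ref{thmain} cannot be lowered in the following situation. We attach
to a cubic equation $F=\lambda$ the elliptic curve
\begin{align}
E\,:\,\eta^2=\xi^3-432\,D(F)\lambda^2.\label{eqE}
\end{align}

\begin{theorem}\label{thsharp}
If $E(\bQ)$ is infinite cyclic, then every equation $F'=\lambda'$ which is $\bQ$-equivalent to
$F=\lambda$ has at most $c\,(1+\log|\lambda'|)^{1/3}$ integer solutions, where $c$ depends only
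on $F$ and $\lambda$.
\end{theorem}

When the curve is allowed to vary, we obtain many more primitive solutions.

\begin{theorem}\label{thmany}
There is an absolute constant $c$ such that, for every sufficiently large $N$, there are an
irreducible cubic form $F\in\bZ[X,Y]$ and an integer $\lambda\geq1$ with
\[
\cN(F,\lambda)\geq N\qquad\text{and}\qquad\log\lambda\leq N^{7/5}(\log N)^c.
\]
\end{theorem}

Here $\lambda\to\infty$ with $N$, by (\ref{eqBS}). Hence for each $\varepsilon>0$ there are
infinitely many $\lambda$ such that $\cN(F,\lambda)>(\log\lambda)^{5/7-\varepsilon}$ for some
irreducible cubic form $F$. In particular, for $d=3$ the right side of (\ref{eqBS}) cannot be
replaced by $(1+\omega(\lambda))^{\kappa}$ with $\kappa<5/7$.

\begin{remark}
All these results are unconditional. The form varies with $\lambda$ in our examples, so they
do not contradict Stewart's conjecture \cite{Ste91} that an absolute bound holds for each
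fixed $F$ once $|\lambda|$ is large in terms of $F$. We do not claim that $5/7$ is optimal.
\end{remark}

We start from rational points, as Mahler did. Instead of clearing their denominators, we adjoin
the points to the lattice $\bZ^2$. A point with denominator $p$ enlarges the lattice only in the
direction of a zero of $F$ modulo $p$. If $p\nmid\lambda$, no $p$-integral solution lies in
that direction, so all such solutions stay primitive. This is made precise in
Section \ref{seLat}. Theorems \ref{thmain} and \ref{thsharp} are proved in Section \ref{seEll}.
Section \ref{seSieve} contains two sieve lemmas, which are used in Section \ref{seMany} to
prove Theorem \ref{thmany}.

\section{Change of lattice}\label{seLat}

For $P=(x,y)\in\bQ_p^2$ we put $\|P\|_p=\max(|x|_p,|y|_p)$. The following lemma goes in the
opposite direction to the classical reduction used in \cite{BS87}, where one passes to
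sublattices in order to remove prime factors from $\lambda$.

\begin{lemma}\label{lemlat}
Let $P_1,\ldots,P_N\in\bQ^2$ be distinct solutions of a cubic Thue equation $F=\lambda$, and let
$b$ be the least common denominator of their coordinates. Assume that\\
{\rm (i)} $\|P_i\|_p=1$ for all $i$ and all primes $p\mid\lambda${\rm ;}\\
{\rm (ii)} for each prime $p$, any two of the $P_i$ which are not in $\bZ_p^2$ generate the same
subgroup of $(\bQ_p/\bZ_p)^2$.\\
Then there is a $\bQ$-equivalent equation $F'=b^2\lambda$ with $\cN(F',b^2\lambda)\geq N$.
\end{lemma}

Note that (ii) holds when the denominators of the $P_i$ are pairwise coprime.

\begin{proof}
Let $w_1,w_2$ be a basis of the lattice $\Lambda=\bZ^2+\bZ P_1+\cdots+\bZ P_N$, and put
\[
F'(X,Y)=b^2F(Xw_1+Yw_2).
\]
The coordinates of each $P_i$ in this basis are integers and satisfy $F'=b^2\lambda$. It
suffices to show, for each prime $p$, that $F'$ has coefficients in $\bZ_p$ and that no $P_i$
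lies in $p\Lambda_p$, where $\Lambda_p=\Lambda\otimes\bZ_p$. The first assertion may be checked
in any basis of $\Lambda_p$.

If $p\nmid b$, then $\Lambda_p=\bZ_p^2$ and the first assertion is clear. The second follows
from (i) when $p\mid\lambda$, and from $F(P_i)=\lambda$ when $p\nmid\lambda$.

Let $e=\ord_pb\geq1$. Then $p\nmid\lambda$ by (i). By (ii), all the $P_i$ outside $\bZ_p^2$ have
norm $p^e$. Write one of them as $P=p^{-e}u$, and extend $u$ to a basis $u,w$ of $\bZ_p^2$. By
(ii) again, $\Lambda_p=\bZ_pP+\bZ_pw$. There are $a_1,a_2,a_3\in\bZ_p$ with
\begin{align}
F(Xu+Yw)=p^{3e}\lambda X^3+a_1X^2Y+a_2XY^2+a_3Y^3.\label{eqloc}
\end{align}
Therefore
\[
p^{2e}F(XP+Yw)=p^{2e}\lambda X^3+a_1X^2Y+p^ea_2XY^2+p^{2e}a_3Y^3
\]
has coefficients in $\bZ_p$.

Suppose that $P_i\in p\Lambda_p$. Then $\|P_i\|_p<p^e$, so $P_i=\alpha u+\beta w$ with
$\alpha,\beta\in\bZ_p$, and $p\mid\beta$. By (\ref{eqloc}), $p$ divides $F(P_i)=\lambda$. This
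is a contradiction.
\end{proof}

\begin{example}
The equation $F_{-1}=1$ has nine integer solutions (see \cite{Hos11}) and also the rational
solution $\frac1{29}(-74,43)$. We may take $w_1=\frac1{29}(3,1)$ and $w_2=\frac1{29}(-2,9)$.
The lemma gives the equation
\[
X^3-4X^2Y-25XY^2-13Y^3=841,
\]
with the ten primitive solutions $(X,Y)=(9x+2y,-x+3y)$ listed in Table 1.
\begin{center}
{\rm Table} $1$\vspace*{3mm}\\
\begin{tabular}{|c|c||c|c|}\hline
$(x,y)$ & $(X,Y)$ & $(x,y)$ & $(X,Y)$\\ \hline
$(1,0)$ & $(9,-1)$ & $(2,-1)$ & $(16,-5)$\\ \hline
$(0,-1)$ & $(-2,-3)$ & $(5,4)$ & $(53,7)$\\ \hline
$(-1,1)$ & $(-7,4)$ & $(4,-9)$ & $(18,-31)$\\ \hline
$(-1,-1)$ & $(-11,-2)$ & $(-9,5)$ & $(-71,24)$\\ \hline
$(-1,2)$ & $(-5,7)$ & $(-74/29,43/29)$ & $(-20,7)$\\ \hline
\end{tabular}
\end{center}
\end{example}

\section{Denominators of rational points}\label{seEll}

We first recall some classical facts, valid over any field in which $6\lambda D(F)\neq0$. Let
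$C$ be the smooth plane cubic $F(X,Y)=\lambda Z^3$, and let $C_\infty$ be the set of its three
geometric points with $Z=0$. These points are flexes. We identify the other points of $C$ with
solutions of $F=\lambda$.

The Hessian $H=\frac14(F_{XY}^2-F_{XX}F_{YY})$ and the cubic covariant $J$ of $F$ have
coefficients which are integer polynomials in those of $F$. They satisfy
\[
J^2=4H^3-27D(F)F^2,\qquad \mathrm{Res}(F,H)=\pm D(F)^2.
\]
Hence $\pi(x,y)=(4H(x,y),4J(x,y))$ defines a morphism $\pi:C\to E$ of degree $3$ to the curve
(\ref{eqE}), with $\pi^{-1}(O)=C_\infty$. If any point of $C_\infty$ is taken as the origin of
$C$, then $\pi$ is an isogeny with kernel $C_\infty$.

Let $\cL$ be the divisor class of a line section of $C$. For points $P_1,\ldots,P_r$ of $C$ and
$\bn=(n_1,\ldots,n_r)\in\bZ^r$ with $\sum n_i\equiv1\pmod3$, let $P(\bn)$ be the unique point of
$C$ in the divisor class
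\begin{align}
\sum_i n_i\,[P_i]-\frac{\sum_in_i-1}{3}\,\cL.\label{eqPn}
\end{align}
It is rational over any field of definition of $C$ and the $P_i$. It equals $\sum n_iP_i$ for
each choice of origin in $C_\infty$, so that $\pi(P(\bn))=\sum n_i\pi(P_i)$. Its formation
commutes with linear changes of $X,Y$ and with good reduction.

Now let $F$ and $\lambda$ be integral and let $p$ be an odd prime. For $Q\in E(\bQ_p)$ put
\[
e_p(Q)=\max\bigl(0,-\tfrac12\ord_p\xi(Q)\bigr),\qquad e_p(O)=\infty.
\]
The formal group of the integral equation (\ref{eqE}), which need not be minimal, gives
\begin{align}
e_p(Q+Q')&\geq\min(e_p(Q),e_p(Q')),\label{eqe1}\\
e_p(nQ)&=e_p(Q)+\ord_pn\qquad\text{if}\ e_p(Q)\geq1\label{eqe2}
\end{align}
(see \cite[Chapters IV and VII]{Sil09}).

\begin{lemma}\label{lemden}
Let $p$ be odd, let $P\in\bQ_p^2$ satisfy $F(P)=\lambda$, and write $\|P\|_p=p^j$. Then
\[
|\,j-e_p(\pi(P))\,|\leq\ord_p(\lambda D(F)).
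\]
\end{lemma}

\begin{proof}
Write $P=p^{-j}u$, $e=e_p(\pi(P))$ and $\delta=\ord_pD(F)$. We have $F(u)=p^{3j}\lambda$ and
$H(P)=p^{-2j}H(u)$. Hence $3j\geq-\ord_p\lambda$ and $0\leq e\leq\max(0,j)$. This proves the
assertion if $j\leq\delta$. If $j>\delta$, then $\ord_pF(u)>2\delta$. Since $\|u\|_p=1$, the
resultant shows that $\ord_pH(u)\leq2\delta$. Thus $j-\delta\leq e\leq j$.
\end{proof}

\begin{lemma}\label{lemcont}
Let $p$ be any prime and $P\in C(\bQ_p)\setminus C_\infty$. There are a neighbourhood $\cU$ of
$P$ in $C(\bQ_p)$ and a positive multiple $M$ of $3$ with the following property. If
$P_1\in\cU$, $P_2,\ldots,P_r\in C(\bQ_p)$ and $\bn\equiv(1,0,\ldots,0)\pmod M$, then
$P(\bn)\notin C_\infty$ and $\|P(\bn)\|_p=\|P\|_p$.
\end{lemma}

\begin{proof}
The profinite group $\Gamma=\mathrm{Pic}^0(C)(\bQ_p)$ acts simply transitively on $C(\bQ_p)$.
Choose an open subgroup $\Gamma'$ such that $\cU=P+\Gamma'$ avoids $C_\infty$ and the norm is
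constant on $\cU$. Put $M=3[\Gamma:\Gamma']$. By (\ref{eqPn}), the class $[P(\bn)]-[P_1]$ is
$M/3$ times an integer combination of the classes $3[P_i]-\cL\in\Gamma$. So it lies in
$\Gamma'$, and $P(\bn)\in\cU$.
\end{proof}

The rational torsion points $Q\neq O$ of a curve $\eta^2=\xi^3+k$ are well known, and all satisfy
$\xi(Q)^3/k\in\{0,-1,-4,8\}$. Consequently, for a rational solution $P$, the point $\pi(P)$ has
infinite order provided that
\begin{align}
\frac{4H(P)^3}{27D(F)F(P)^2}\notin\{0,1,4,-8\}.\label{eqtors}
\end{align}
For $F=F_m$ and $P=(1,0)$ the left side is $4(m^2+3m+9)/27$. So $F_m=1$ has infinitely many
rational solutions if $m\geq-1$ and $m\neq3$.

\begin{example}\label{exshort}
We can already disprove the conjecture. Take $F_{-1}=1$, $r=1$, $P_1=(1,0)$ and $Q=\pi(P_1)$.
The polynomial $F_{-1}(X,1)$ is irreducible modulo $2$ and $3$, and $F_{-1}(X+2,1)$ is
Eisenstein at $7$. Hence no rational solution has $2$, $3$ or $7$ in its denominator.

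Let $\ell\neq\ell'$ be primes congruent to $1$ modulo $3$, and suppose that a prime $p$ divides
the denominators of both $P(\ell)$ and $P(\ell')$. As $D(F_{-1})=49$, it is a prime of good
reduction. The order of $Q$ modulo $p$ divides $\ell$ and $\ell'$, so it is $1$. This is
impossible, because $Q$ has integer coordinates. Thus the distinct points $P(\ell)$ have
pairwise coprime denominators, and Lemma \ref{lemlat} applies to any finite number of them.
Prime multiples of a point were used in a similar way by Poonen \cite{Poo03b}.
\end{example}

To reach the exponent in Theorem \ref{thmain}, we need a set of multiples of positive density.
Their denominators are no longer coprime, and we use the full strength of condition (ii).

\begin{proof}[Proof of Theorem \ref{thmain}]
Each $\cN(F',\lambda')$ is at most the number of rational solutions of $F=\lambda$. Suppose
that this number is infinite. Choose a rational solution $P_1$ such that $Q=\pi(P_1)$ has
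infinite order. After rescaling $P_1$ and replacing $\lambda$ by $F(P_1)$, which is a
$\bQ$-equivalence, we may assume that $P_1$ is a primitive integer vector. We use (\ref{eqPn})
with $r=1$. The points $P(n)$, $n\equiv1\pmod3$, are distinct and lie outside $C_\infty$.

Let $S$ be the set of primes dividing $6\lambda D(F)$, and put
\begin{align}
B_n=\prod_{p\notin S}p^{\,e_p(nQ)}\qquad(n\geq1).\label{eqBn}
\end{align}
Since the height is quadratic, $\log B_n\ll n^2$. For $p\notin S$ let $\rho(p)$ be the order of
$Q$ modulo $p$. Then $p\mid B_n$ if and only if $\rho(p)\mid n$. Put
$l(p)=\mathrm{lcm}(p,\rho(p))$. We claim that
\begin{align}
\sum_{p\notin S}\frac1{l(p)}<\infty\label{eqconv}
\end{align}
(cf.\ \cite{Kim20} for arguments of this kind).

The primes with $\rho(p)\leq y$ divide $\prod_{n\leq y}B_n$, so there are $O(y^3)$ of them.
Hence only $O(x^{3/4})$ primes $p\leq x$ satisfy $\rho(p)\leq p^{1/4}$. If $p\geq7$ and
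$p\mid\rho(p)$, then $\#E(\bF_p)=p$ by Hasse's bound. The reduction is then ordinary with
$j$-invariant $0$, and its Frobenius is an element of $\bZ[(1+\sqrt{-3})/2]$ of trace $1$ and
norm $p$. So $4p=1+3k^2$ for an integer $k$, which holds for only $O(x^{1/2})$ primes $p\leq x$.
The sum of $1/p$ over these two sets of primes converges. All other primes $p\geq7$ satisfy
$l(p)>p^{5/4}$. This proves (\ref{eqconv}).

Choose $w$ such that the terms of (\ref{eqconv}) with $p>w$ have sum less than $1/2$. By
Lemma \ref{lemcont}, there is a multiple $M$ of $3$, divisible by all primes up to $w$, such that
\begin{align}
\|P(n)\|_p=1\qquad\text{for}\ p\in S,\ n\equiv1\!\!\pmod M.\label{eqS}
\end{align}
Let $\cA$ be the set of positive integers $n\leq x$ with $n\equiv1\pmod M$ which are divisible
by no $l(p)$, $p\notin S$. Only primes with $w<p\leq x$ can exclude an integer from this
progression, and each excludes at most $x/(Ml(p))+1$ of them. Therefore
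\[
\#\cA\geq\frac{x}{2M}-O\Bigl(\frac x{\log x}\Bigr).
\]

We check the hypotheses of Lemma \ref{lemlat} for the points $P(n)$, $n\in\cA$. Condition (i)
follows from (\ref{eqS}). By (\ref{eqS}) and Lemma \ref{lemden}, the denominator of $P(n)$ is
$B_n$. Suppose that $p$ divides $B_n$ and $B_{n'}$, with $n,n'\in\cA$. Then $\rho(p)$ divides
$n$ and $n'$, and so $p\nmid nn'$ by the definition of $\cA$. By (\ref{eqe2}), both points have
norm $p^e$, where $e=e_p(\rho(p)Q)$. Write $P(n)=p^{-e}u$ and $P(n')=p^{-e}u'$.

Both points reduce modulo $p$ to points of $C_\infty$. Take the reduction of $P(n)$ as the origin
of $C$ over $\bF_p$. Then $n\overline{P}_1=0$, so the order of $\overline{P}_1$ is prime to $3$.
The reduction $n'\overline{P}_1$ of $P(n')$ lies in the group $C_\infty$ of order $3$, and so it
is the origin too. Thus $u$ and $u'$ define the same zero of $F$ in $\mathbb{P}^1(\bF_p)$. This
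zero is simple, and $F(u)\equiv F(u')\equiv0\pmod{p^{e}}$. By Hensel's lemma, $u'$ is congruent
modulo $p^e$ to a unit multiple of $u$. This is condition (ii).

Lemma \ref{lemlat} now gives an equation $F'=\lambda'$ with at least $\#\cA\gg x$ primitive
solutions and
\[
\log|\lambda'|\leq\log|\lambda|+2\sum_{n\leq x}\log B_n\ll x^3.
\]
We take $x$ to be a sufficiently large constant multiple of $N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corfield}]
Let $F=\mathrm{N}_{K/\bQ}(X-\alpha Y)$, where $\alpha$ is an algebraic integer generating $K$.
The rational function $H^3/F^2$ is not constant. So there is a primitive vector
$P_1\equiv(1,0)\pmod2$ which satisfies (\ref{eqtors}), and $F(P_1)$ is odd. We apply the
preceding construction to the equation $F=F(P_1)$. Since the $B_n$ are odd, we get
$F'=\lambda'$ with $\lambda'$ odd and $\cN(F',\lambda')\geq N$. We may divide this equation by
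the content of $F'$.

For each prime $p\mid\lambda'$, the form $F'$ now has at most three zeros among the $p+1\geq4$
points of $\mathbb{P}^1(\bF_p)$. After a substitution in $\mathrm{SL}_2(\bZ)$, we may therefore
assume that $a=F'(1,0)$ is prime to $\lambda'$. The form $a^2F'(X/a,Y)$ is monic and integral,
so it equals $\mathrm{N}_{K/\bQ}(X-\theta Y)$ for an algebraic integer $\theta$ generating $K$.
If $(x,y)$ is a primitive solution of $F'=\lambda'$, then $\gcd(a,y)$ divides $\lambda'$ and
hence equals $1$. So $(ax,y)$ is a primitive solution of
$\mathrm{N}_{K/\bQ}(X-\theta Y)=a^2\lambda'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thsharp}]
Let $Q$ generate $E(\bQ)$, and define $S$, $B_n$ and $\rho(p)$ as above. Let $B_n^*$ be the part
of $B_n$ composed of the primes with $\rho(p)=n$. The $B_n^*$ are pairwise coprime. We estimate
them as in \cite{Sil88}.

By Siegel's theorem \cite[Theorem IX.3.1]{Sil09}, each fixed place contributes $o(n^2)$ to the
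height of $\xi(nQ)$. Hence there is $h>0$ such that $\log B_n\sim hn^2$ and
$\log B_n\leq hn^2+O(1)$. By (\ref{eqe2}), $B_n/B_n^*$ divides $\prod_{\ell\mid n}\ell
B_{n/\ell}$, where $\ell$ runs over primes. Since $\sum_\ell\ell^{-2}<1/2$, we obtain
\begin{align}
\log B_n^*\geq hn^2/2\qquad\text{for all large }n.\label{eqprim}
\end{align}

The integer solutions of $F'=\lambda'$ correspond to a set $\Sigma$ of rational solutions of
$F=\lambda$, which we may assume non-empty. For $P,P'\in\Sigma$, the form
$(\lambda'/\lambda)F(XP+YP')$ has integer coefficients. Let $I$ be the set of $n\geq1$ such that
$\pi(P)=\pm nQ$ for some $P\in\Sigma$. Then $\#\Sigma\leq6\,\#I$.

Let $P'\in\Sigma$ correspond to the least element of $I$, and let $P\in\Sigma$ correspond to
another element $n$. Suppose that $e=\ord_pB_n^*\geq1$. By Lemma \ref{lemden}, we have
$P'\in\bZ_p^2$ and $P=p^{-e}u$ with $\|u\|_p=1$. The coefficient of $X^2Y$ in $F(XP+YP')$ is
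$p^{-2e}\,\nabla F(u)\cdot P'$. Modulo $p$, the vector $u$ is a simple zero of $F$. So the
linear form $\nabla F(u)$ is non-zero modulo $p$, and its kernel is spanned by $u$. The
vector $P'$ is not in this kernel, because $p\nmid F(P')$. Hence $\nabla F(u)\cdot P'$ is a
$p$-adic unit, and $p^{2e}\mid\lambda'$.

It follows that $\lambda'$ is divisible by the product of the $B_n^*$ over
$n\in I\setminus\{\min I\}$. By (\ref{eqprim}), we conclude that
$(\#I)^3\ll1+\log|\lambda'|$.
\end{proof}

\section{Sieve results}\label{seSieve}

We use the fundamental lemma of the sieve in the following form, which is obtained from
\cite[Fundamental Lemma 6.3]{IK04} and Mertens' theorem.

\begin{lemma}\label{lemfund}
For each $c_0\geq1$ there are $\delta>0$ and an integer $s\geq1$ with the following property.
Let $\cV$ be a finite set, let $z\geq w\geq2c_0$, and for each prime $p\in(w,z]$ let
$\cV_p\subset\cV$ and $0\leq g(p)\leq c_0/p$. Suppose that $X>0$ and that
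\[
\Bigl|\,\#\bigcap_{p\mid k}\cV_p-X\prod_{p\mid k}g(p)\Bigr|\leq r_k
\]
for all squarefree $k$ composed of these primes, including $k=1$. Then at least
$\delta X(\log z)^{-c_0}-\sum_{k\leq z^s}r_k$ elements of $\cV$ lie in no $\cV_p$.
\end{lemma}

For large primes we need the sieve of Ekedahl \cite{Eke91}, with polynomial dependence on the
data. We follow the induction of Poonen \cite{Poo03a}. The \textit{size} of a non-zero integer
polynomial is the sum of its total degree and the logarithm of the largest absolute value of
its coefficients.

\begin{lemma}\label{lemgeo}
For each $k\geq0$ there is a constant $\gamma_k$ with the following property. Let $f,g$ be
non-zero coprime elements of $\bZ[x_1,\ldots,x_k]$ of size at most $L$, where $L\geq2$, and let
$3\leq z\leq T$ be integers. Then the proportion of $x\in\{1,\ldots,T\}^k$ for which $f(x)$ and
$g(x)$ have a common prime divisor $p>z$ is at most $L^{\gamma_k}(\log T)/z$.
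\end{lemma}

\begin{proof}
The case $k=0$ is trivial. Let $k\geq1$; implied constants depend on $k$. By Gelfond's
inequality, $f$ and $g$ have $O(L)$ irreducible factors, each of size $O(L)$. So we may assume
that $f$ and $g$ are irreducible. If neither involves $x_k$, the induction hypothesis applies.

Suppose that $f$ involves $x_k$, and put $x'=(x_1,\ldots,x_{k-1})$. Let $r(x')$ be the resultant
of $f$ and $g$ with respect to $x_k$, or $g$ itself if $g$ does not involve $x_k$. Then $r$ is
non-zero, has size $L^{O(1)}$ and lies in the ideal $(f,g)$. As $f$ is irreducible, each
irreducible factor $t$ of $r$ is coprime to some coefficient $a_t(x')$ of $f$, viewed as a
polynomial in $x_k$.

We discard those $x'$ for which $r(x')=0$, and those for which $t(x')$ and $a_t(x')$ have a
common prime divisor $p>z$ for some $t$. The first set has proportion at most $(\deg r)/T$. By
induction, the second has proportion at most $L^{O(1)}(\log T)/z$.

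Fix any remaining $x'$. A common prime divisor $p>z$ of $f(x)$ and $g(x)$ divides the non-zero
integer $r(x')$, which leaves at most $L^{O(1)}\log T$ possibilities. For each such $p$, the
polynomial $f(x',x_k)$ in $x_k$ is non-zero modulo $p$. So it vanishes modulo $p$ for a
proportion at most $L(1/p+1/T)\leq2L/z$ of the values of $x_k$. Summing over $p$ finishes the
proof.
\end{proof}

\section{Proof of Theorem \ref{thmany}}\label{seMany}

Let $W$ be the scheme over $\bZ[1/6]$ which parametrizes tuples $(G,P_1,\ldots,P_5)$, where $G$
is a binary cubic form with invertible discriminant and the $P_i$ are points of the curve
$G(X,Y)=Z^3$. Its fibres over $\bZ[1/6]$ are geometrically irreducible of dimension $9$. The
next lemma uses a fibration in diagonal cubics (cf.\ \cite{COV15} for a related construction).

\begin{lemma}\label{lemuni}
There is a dominant rational map $\varphi:\mathbb{A}^9\dashrightarrow W_\bQ$, defined over $\bQ$,
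such that the pull-back of $G$ is irreducible over the function field of $\mathbb{A}^9$.
\end{lemma}

\begin{proof}
On a dense open set we may write $P_i=(s_i:1:t_i)$ with distinct $s_i$. By Lagrange
interpolation, a cubic form with $G(s_i,1)=t_i^3$ for $1\leq i\leq5$ exists if and only if
\begin{align}
\sum_{i=1}^5\frac{t_i^3}{\prod_{j\neq i}(s_i-s_j)}=0,\label{eqcubic}
\end{align}
and it is then unique. Hence $\bQ(W)$ is the function field of the affine cone over the smooth
cubic threefold $V$ defined by (\ref{eqcubic}) over $\bQ(s_1,\ldots,s_5)$.

This threefold contains the line $t_i=\alpha s_i+\beta$. We apply the classical construction
of \cite[Appendix B]{CG72}. The pairs consisting of a point of this line and a tangent line to
$V$ at that point form the projectivization of a vector bundle on the line. This variety is
rational over the ground field. Sending the tangent line to its third intersection with $V$
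gives a dominant map of degree $2$.

Therefore $\bQ(W)$ has a quadratic extension which is purely transcendental over $\bQ$. The
generic binary cubic form is irreducible. It remains so over $\bQ(W)$, since the generic fibre of
$W$ over the space of forms is geometrically integral. An irreducible cubic also remains
irreducible over a quadratic extension.
\end{proof}

Let $\bv=(v_1,\ldots,v_9)$ be the coordinates on $\mathbb{A}^9$. We fix a non-zero polynomial
$\Delta\in6\,\bZ[\bv]$ such that $\varphi$ extends to a quasi-finite morphism
\[
\varphi:U=\mathrm{Spec}\,\bZ[\bv,1/\Delta]\longrightarrow W,\qquad
\bv\longmapsto(G_\bv,P_{1,\bv},\ldots,P_{5,\bv}).
\]
Its geometric fibres have bounded cardinality. Replacing $\Delta$ by a power, we may assume that
$F_\bv=\Delta(\bv)G_\bv$ has coefficients in $\bZ[\bv]$. The discriminant $D(F_\bv)$ is a unit on
$U$, so it divides a power of $\Delta$.

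We apply Section \ref{seEll} to the equation $F_\bv=\Delta(\bv)$. This gives an elliptic curve
$E_\bv$ over $U$ with sections
\[
Q_\bv(\bn)=\sum_{i=1}^5n_i\,\pi(P_{i,\bv})\qquad(\bn\in\bZ^5).
\]
If $\sum n_i\equiv1\pmod3$, then (\ref{eqPn}) defines a point $P_\bv(\bn)$ with
$\pi(P_\bv(\bn))=Q_\bv(\bn)$.

Since $\varphi$ is dominant, $Q_\bv(\bn)$ is not identically $O$ for $\bn\neq0$. Write its
$\xi$-coordinate as a quotient of coprime elements of $\bZ[\bv]$. Let $f_\bn$ be the
denominator, with all irreducible factors of $\Delta$ removed. As $\bZ[\bv,1/\Delta]$ is
factorial, the points of $U$ at which $f_\bn$ vanishes are those at which this coordinate is not
regular. Hence, at every point of $U$ in any characteristic,
\begin{align}
f_\bn(\bv)=0\quad\Longleftrightarrow\quad Q_\bv(\bn)=O.\label{eqfn}
\end{align}

\begin{lemma}\label{lemf}
{\rm (i)} If $\bn\ne0$, $R\geq2$ and all $|n_i|\leq R$, then $f_\bn$ has size at most
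$R^{O(1)}$.\\
{\rm (ii)} If $\bn$ and $\bn'$ are linearly independent, then $f_\bn$ and $f_{\bn'}$ are coprime
in $\bZ[\bv]$.\\
{\rm (iii)} There is a constant $c_0\geq1$ such that $\Delta f_\bn$ has at most $c_0p^8$ zeros in
$\bF_p^9$, for every prime $p$ and every primitive $\bn$ with $\sum n_i\equiv1\pmod3$.
\end{lemma}

\begin{proof}
(i) We obtain $Q_\bv(\bn)$ from the fixed sections $\pm\pi(P_{i,\bv})$ by $O(\log R)$ doublings
and additions. Each operation multiplies a bound for the sizes of the numerators and
denominators by at most a constant. By Gelfond's inequality, so does passing to a divisor.

(ii) Consider a geometric fibre $C^5$ of $W$ over the space of forms, with origin in
$C_\infty$. The two linear combinations given by $\bn$ and $\bn'$ define a surjective
homomorphism $C^5\to E^2$, whose kernel has dimension $3$. So, over any algebraically closed
field, the locus in $W$ where both combinations vanish has dimension at most $4+3=7$. By
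(\ref{eqfn}) and quasi-finiteness, the same holds for the common zeros of $f_\bn$ and
$f_{\bn'}$ in $U$. A common irreducible factor would not divide $\Delta$. It would give a locus
of dimension $8$ in characteristic zero if it were non-constant, and one of dimension $9$ in
characteristic $p$ if it were a prime number $p$.

(iii) By increasing $c_0$ we may ignore the primes dividing the content of $\Delta$. For the
other primes, $\Delta$ has $O(p^8)$ zeros. By (\ref{eqfn}) and the bound on the fibres of
$\varphi$, it remains to count the points of $W(\bF_p)$ with $P(\bn)\in C_\infty$. There are at
most $p^4$ forms $G$. For each of them, choose an origin in $C(\bF_p)$. The map
$(P_1,\ldots,P_5)\mapsto P(\bn)$ is a translate of the homomorphism $C(\bF_p)^5\to C(\bF_p)$
with coefficients $n_i$. This homomorphism is surjective because $\bn$ is primitive. Hence at
most $3\,(\#C(\bF_p))^4=O(p^4)$ tuples map into $C_\infty$.
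\end{proof}

\begin{proof}[Proof of Theorem \ref{thmany}]
We look for a parameter $\bv\in\bZ^9$ at which Lemma \ref{lemlat} applies, after a scaling, to
many of the points $P_\bv(\bn)$. All implied constants are independent of the large integer $R$
introduced below.

\medskip\noindent
(i) \textit{Small primes.}
By Lemma \ref{lemuni} and Hilbert's irreducibility theorem, there is $\bv_0\in\bZ^9$ such that
$\Delta(\bv_0)\neq0$, the point $P_{1,\bv_0}$ is not at infinity, and $G_{\bv_0}$ is irreducible.
By Chebotarev's theorem, $G_{\bv_0}$ is irreducible over $\bQ_{p_0}$ for some prime $p_0$. Fix
$w\geq\max(2c_0,p_0,3)$.

Let $p\leq w$. The map $A\mapsto G_{\bv_0}\circ A$ from $\mathrm{GL}_2$ to the four-dimensional
space of cubic forms is \'etale, since the stabilizer of $G_{\bv_0}$ is finite. By the inverse
function theorem, for $\bv$ close to $\bv_0$ in $\bZ_p^9$ we have $G_\bv=G_{\bv_0}\circ A$ with
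$A\in\mathrm{GL}_2(\bZ_p)$ close to the identity. This matrix identifies the two curves,
preserves $\|\cdot\|_p$, and sends $P_{1,\bv}$ to a point close to $P_{1,\bv_0}$.

We may therefore apply Lemma \ref{lemcont} on the fixed curve belonging to $\bv_0$. We obtain a
positive integer $M'$ composed of primes up to $w$, and a positive multiple $M$ of $3$, with the
following property. If $\bv\equiv\bv_0\pmod{M'}$ and $\bn\equiv(1,0,0,0,0)\pmod M$, then
$\Delta(\bv)\neq0$, the form $F_\bv$ is irreducible, $P_\bv(\bn)$ is not at infinity, and
\begin{align}
\|P_\bv(\bn)\|_p=\|P_{1,\bv_0}\|_p\qquad(p\leq w).\label{eqsmall}
\end{align}

\medskip\noindent
(ii) \textit{Choice of the parameter.}
Let $\cB$ be the set of primitive vectors $\bn\in\{1,\ldots,R\}^5$ with
$\bn\equiv(1,0,0,0,0)\pmod M$. Then $\#\cB\gg R^5$, and distinct elements of $\cB$ are linearly
independent. Let $a\geq6$ be an integer to be fixed below, let $s$ be as in
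Lemma \ref{lemfund}, and put
\[
z=R^a,\qquad T=z^{3s},\qquad
\cV=\{\bv\in\{1,\ldots,T\}^9\mid\bv\equiv\bv_0\!\!\pmod{M'}\}.
\]
For $\bv\in\cV$, let $\cB(\bv)$ be the set of $\bn\in\cB$ such that $\Delta(\bv)f_\bn(\bv)$ is
divisible by no prime in $(w,z]$.

Fix $\bn\in\cB$, and let $g(p)p^9$ be the number of zeros of $\Delta f_\bn$ modulo $p$. By
Lemma \ref{lemf} (iii), $g(p)\leq c_0/p$. Let $k\leq T$ be squarefree and composed of primes in
$(w,z]$. Each residue class modulo $kM'$ contains $(T/kM')^9+O((T/k)^8)$ points of
$\{1,\ldots,T\}^9$. So Lemma \ref{lemfund} applies with $X=(T/M')^9$ and with $r_k\ll kT^8$ for
$k\leq z^s$. The total error is $O(z^{2s}T^8)=O(T^{9-1/3})$. Summing over $\bn$, we obtain
\begin{align}
\sum_{\bv\in\cV}\#\cB(\bv)\gg R^5\,T^9(\log R)^{-c_0}.\label{eqavg}
\end{align}

Call $\bv$ \textit{exceptional} if, for some distinct $\bn,\bn'\in\cB$, either
$f_{\bn-\bn'}(\bv)=0$ or the integers $f_\bn(\bv)$ and $f_{\bn'}(\bv)$ have a common prime
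divisor $p>z$. By Lemma \ref{lemgeo} and Lemma \ref{lemf} (i), (ii), there are at most
$R^{c_1}T^9(\log T)/z$ exceptional $\bv$, where $c_1\geq0$ does not depend on $a$. We fix
$a\geq c_1+6$. The exceptional $\bv$ then contribute $O(T^9R^{-1}\log R)$ to (\ref{eqavg}).
Hence, for large $R$, there is a non-exceptional $\bv\in\cV$ with
\[
\#\cB(\bv)\gg R^5(\log R)^{-c_0}.
\]

We fix this $\bv$. By (\ref{eqfn}), the points $P_\bv(\bn)$, $\bn\in\cB$, are distinct. Let $S$
consist of the primes up to $w$ and the prime divisors of $\Delta(\bv)$. For $p\notin S$,
Lemma \ref{lemden} and (\ref{eqfn}) show that $P_\bv(\bn)\notin\bZ_p^2$ if and only if
$p\mid f_\bn(\bv)$. By our choice of $\bv$,
\begin{align}
\#\{\bn\in\cB(\bv)\mid P_\bv(\bn)\notin\bZ_p^2\}\leq1\qquad(p\notin S).\label{eqone}
\end{align}

\medskip\noindent
(iii) \textit{The remaining primes of $S$.}
Since $\cB(\bv)$ is non-empty, every prime $p\in S$ with $p>w$ satisfies $p>z$. As
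$|\Delta(\bv)|\leq z^{O(1)}$, there are $O(1)$ such primes, and
$\ord_p(\Delta(\bv)D(F_\bv))=O(1)$ for each of them. Fix one such $p$.

We claim that $e_p(Q_\bv(\bn))$ takes at most five positive values for $\bn\in\cB$. Suppose
that $\bn_1,\ldots,\bn_6$ give six distinct positive values. By Cramer's rule, there is a
non-trivial relation $\sum k_j\bn_j=0$ with integers $|k_j|\leq5!\,R^5<p$. By (\ref{eqe2}), the
terms with $k_j\neq0$ in the identity $\sum k_jQ_\bv(\bn_j)=O$ have distinct finite values of
$e_p$. The term with the least value is minus the sum of the others, which contradicts
(\ref{eqe1}).

By Lemma \ref{lemden}, $\|P_\bv(\bn)\|_p$ therefore takes $O(1)$ values. Combining this with
(\ref{eqsmall}), we find a subset $\cB'\subset\cB(\bv)$ with
\begin{align}
\#\cB'\gg R^5(\log R)^{-c_0}\label{eqcount}
\end{align}
such that, for every $p\in S$, the norm $\|P_\bv(\bn)\|_p$ is the same for all $\bn\in\cB'$.

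\medskip\noindent
(iv) \textit{Construction of the equation.}
Put $q=\prod_{p\in S}\|P_\bv(\bn)\|_p$, where $\bn\in\cB'$, and write $q=q_1/q_2$ in lowest
terms. The points $qP_\bv(\bn)$, $\bn\in\cB'$, have norm $1$ at every $p\in S$. They are
solutions of
\[
q_2^3F_\bv(X,Y)=q_1^3\Delta(\bv),
\]
whose right side is composed of primes in $S$. By (\ref{eqone}), their denominators $b_\bn$ are
pairwise coprime. Lemma \ref{lemlat} gives an irreducible cubic equation $F=\lambda$ with
\[
\cN(F,\lambda)\geq\#\cB',\qquad\lambda=q_1^3\,\Delta(\bv)\prod_{\bn\in\cB'}b_\bn^2.
\]

It remains to bound $\lambda$. The coefficients of $E_\bv$ and the points $\pi(P_{i,\bv})$ have
logarithmic height $O(\log T)=O(\log R)$. On $E_\bv$, the canonical height differs from half
the logarithmic height of $\xi$ by $O(\log R)$ (see \cite{Sil90}). Hence
$\xi(Q_\bv(\bn))$ has logarithmic height $O(R^2\log R)$ for $\bn\in\cB$. By Lemma \ref{lemden}
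and (\ref{eqsmall}), both $\log b_\bn$ and $\log q_1$ are $O(R^2\log R)$. Therefore
\[
\log|\lambda|\ll R^7\log R.
\]

Given a large $N$, take $R=\lceil N^{1/5}(\log N)^{c_0}\rceil$. Then $\#\cB'\geq N$ by
(\ref{eqcount}), and $\log|\lambda|\leq N^{7/5}(\log N)^{7c_0+2}$. Changing the sign of both
sides of the equation if necessary, we have $\lambda\geq1$.
\end{proof}

\end{document}
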